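# Normal Presentation on General Abelian Varieties

Claude

*Autonomous unpublished manuscript*

**Introduction**
**1. Background material**
**2. General results on face rings over an elliptic curve**
**3. Simplices, theta functions and degenerations of abelian varieties**
**4. Normal presentation on general abelian varieties**
**5. Koszul algebras**
**References**

## Introduction

We study how many sections a polarization on a general abelian variety needs in order to be *normally presented*. Let $X$ be a complex abelian variety of dimension $g$ and let $L$ be an ample line bundle of type $(d_1,\dots,d_g)$, so that $h^0(L)=d_1\cdots d_g$. Put
$$R(L)=\bigoplus_{k\ge 0}H^0(X,L^{\otimes k}).$$
One calls $L$ *normally generated* if $\operatorname{Sym}H^0(L)\to R(L)$ is onto, and *normally presented* if, in addition, quadrics generate the kernel. These are the properties $N_0$ and $N_1$. A stronger requirement is that $R(L)$ be *Koszul*, which means that $\mathbb C$ has a linear free resolution over $R(L)$.

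Our main result (Theorem 4.2) determines asymptotically where normal presentation begins.

> *For $g\ge2$, a general polarized abelian variety of type $(1,\dots,1,d)$ is normally presented if*
> $$d\ \ge\ 3\cdot 2^g-2 .$$
> *No ample line bundle, of any type, with $h^0(L)\le 3\cdot2^g-2\,(3/2)^g$ is normally presented.*

The threshold is therefore $(3+o(1))\,2^g$. We also give a criterion for arbitrary types (Theorem 4.1).

In Section 5 we prove that $R(L)$ is Koszul for a very general $(X,L)$ of type $(1,\dots,1,d)$ with $d\ge (g+6)2^{g-1}-3$. The Koszul property requires $h^0(L)\ge(4-o(1))2^g$, so here our two bounds still differ by a factor linear in $g$. We do not treat $N_p$ for $p\ge2$.

Let us review what was known. For powers of an ample line bundle $A$ the situation is classical. The bundle $A^{\otimes m}$ is normally generated for $m\ge3$ (Koizumi [Ko]), has Koszul coordinate ring for $m\ge4$ (Kempf [K]), and satisfies $N_p$ for $m\ge p+3$ (Pareschi [P]). These theorems do not apply to primitive polarizations. For those, Gross and Popescu [GrP] proved that the ideal of a general abelian surface of type $(1,d)$ is generated by quadrics when $d\ge10$. This is the case $g=2$ of our bound.

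In higher dimension, Lazarsfeld, Pareschi and Popa [LPP] obtained $N_p$ when the Seshadri constant of $L$ exceeds $(p+2)g$. Caucci [C] obtained it when the threshold $\beta(L)$ of Jiang and Pareschi [JP] is less than $1/(p+2)$. The work closest to ours is that of Ito [I2]. He showed that a general $(X,L)$ of type $(1,\dots,1,d)$ satisfies $N_p$ if $d\ge\sum_{i=0}^g(p+2)^i$. For $p=0$ this is sharp and proves a conjecture of Fuentes García. For $p=1$ it reads $d\ge(3^{g+1}-1)/2$, and as far as we know this was the best bound valid in all dimensions. Since $\beta(L)\ge h^0(L)^{-1/g}$ (see [I1]), Caucci's criterion cannot give $N_1$ unless $h^0(L)>3^g$.

We argue by degeneration, following the construction of Mumford [M2]. Degenerations over an elliptic curve were used by Debarre, Hulek and Spandaw [DHS] to prove very ampleness. Degenerations to Stanley–Reisner schemes were used in [GrP] to study the equations of surfaces. Our limit ring combines the two: it is a Stanley–Reisner ring whose vertices move on an elliptic curve $E$. The main step (Proposition 2.1) bounds its Tor groups by the cohomology of explicit line bundles on the powers of $E$. After that, one only has to count positive eigenvalues of tridiagonal Hermitian forms.

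## 1. Background material

**Convention.** The ground field is $\mathbb C$, and $g\ge2$. The moduli space of polarized abelian varieties of a given type is irreducible ([BL], Chapter 8). *General* means outside a proper closed subvariety of it, and *very general* means outside countably many such subvarieties.

Let $R$ be a commutative graded algebra with $R_0=\mathbb C$ and finite-dimensional graded pieces. We write
$$b_{i,k}(R)=\dim\operatorname{Tor}^R_i(\mathbb C,\mathbb C)_k .$$
This number is zero for $k<i$. The algebra $R$ is Koszul if and only if it is also zero for all $k>i$.

**Lemma 1.1.** *The algebra $R$ is generated by $R_1$ with quadratic relations if and only if $b_{1,k}(R)=0$ for $k\ge2$ and $b_{2,k}(R)=0$ for $k\ge3$.*

*Proof.* See [PP], Chapter 1, §5. Commutators are quadratic, so it does not matter whether the relations are taken in the tensor algebra or in the symmetric algebra. ∎

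**Observation 1.2.** *Each $b_{i,k}$ is upper semicontinuous in a family of graded algebras with constant Hilbert function.*

Indeed, the part of degree $k$ of the reduced bar complex is a finite complex of finite-dimensional spaces, and its matrices are built from the structure constants.

**Lemma 1.3.** *Fix a type.*

(a) *Suppose that for each pair $(i,k)$ with $i\in\{1,2\}$ and $k>i$ there is some $(X,L)$ of that type with $b_{i,k}(R(L))=0$. Then the general $(X,L)$ is normally presented.*

(b) *If the same holds for every pair with $k>i\ge1$, then $R(L)$ is Koszul for the very general $(X,L)$.*

*Proof.* By Observation 1.2 each condition $b_{i,k}=0$ is Zariski open. This proves (b).

For (a) we must see that finitely many conditions suffice. Positive powers of $L$ have no higher cohomology. We use the theory of regularity ([M1], Lecture 14). By Lemma 1.1 the very general $L$ is normally generated, hence very ample, so the general $L$ is very ample. For such $L$ the sheaf $\mathcal O_X$ is $(g+1)$-regular, so $R(L)$ is generated in degrees at most $g+1$. If $L$ is moreover normally generated, the ideal of $X$ is $(g+2)$-regular, so it is generated in degrees at most $g+2$. Thus only the conditions with $k\le g+2$ are needed. ∎

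The only other tool we need is the vanishing theorem of Mumford and Kempf.

**Theorem 1.4** ([BL], Theorem 3.4.5). *Let $W$ be a line bundle on a complex torus of dimension $l$. If the Hermitian form $c_1(W)$ is positive definite on a subspace of dimension $s$, then $H^j(W)=0$ for all $j>l-s$.*

## 2. General results on face rings over an elliptic curve

In this section we fix the following data:

- a finite set $\mathcal D\subset\mathbb Z^n$ with $0\in\mathcal D$ and $\mathcal D=-\mathcal D$;
- a subgroup $\Gamma\subset\mathbb Z^n$ of finite index;
- an elliptic curve $E$, with a line bundle $\mathcal L$ of degree $d>0$;
- an injective homomorphism $a:\mathbb Z^n\to E$.

A *face* is a nonempty set $\tau\subset\mathbb Z^n$ such that $v-v'\in\mathcal D$ for all $v,v'\in\tau$. Its *star* is the finite set
$$\operatorname{st}(\tau)=\bigcap_{v\in\tau}(v+\mathcal D).$$
A monomial in variables $x_v$, $v\in\mathbb Z^n$, is *admissible* if it equals $1$ or its support is a face. The letter $m$ always denotes an admissible monomial, and $m+\gamma$ denotes its translate by $\gamma$. The group $\Gamma$ acts freely, with finitely many orbits, on the faces and on the admissible monomials of each positive degree. We fix a set $\Sigma$ of representatives of the orbits of faces.

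For $m=x_{v_1}\cdots x_{v_k}$ let
$$\mathcal L_m=t_{a(v_1)}^*\mathcal L\otimes\dots\otimes t_{a(v_k)}^*\mathcal L ,$$
where $t$ denotes translation. Then $t_{a(\gamma)}^*\mathcal L_m=\mathcal L_{m+\gamma}$. For a face $\tau$ we put $x_\tau=\prod_{v\in\tau}x_v$ and $\mathcal L_\tau=\mathcal L_{x_\tau}$.

The *face ring* $R$ of these data has $R_0=\mathbb C$ and
$$R_k=\Big(\prod_{\deg m=k}H^0(E,\mathcal L_m)\Big)^{\Gamma}\qquad(k\ge1).$$
An element of $R_k$ is thus a family $(f_m)$ with $f_{m+\gamma}(z)=f_m(z+a(\gamma))$ for all $\gamma\in\Gamma$. The product is
$$(ff')_m=\sum_{m'm''=m}f_{m'}f'_{m''}.$$

For two faces $\sigma,\tau$ let
$$Z(\sigma,\tau)=\Gamma\cap(\operatorname{st}(\sigma)-\tau),$$
where the minus sign denotes the set of differences. To a sequence of faces $\tau_1,\dots,\tau_l$ we attach the following line bundle on $E^l$:
$$W(\tau_1,\dots,\tau_l)=(\mathcal L_{\tau_1}\boxtimes\dots\boxtimes\mathcal L_{\tau_l})\Big(-\sum_{p=1}^{l-1}\ \sum_{u\in Z(\tau_p,\tau_{p+1})}\{z_{p+1}-z_p=a(u)\}\Big).$$

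**Proposition 2.1.** *For all $i$ and all $k\ge1$,*
$$b_{i,k}(R)\ \le\ \sum h^{k-i}\big(E^l,\,W(\tau_1,\dots,\tau_l)\big).$$
*The sum runs over all $l\ge1$ and all $(\tau_1,\dots,\tau_l)\in\Sigma^l$ with $|\tau_1|+\dots+|\tau_l|=k$.*

This may be seen as a global version of Fröberg's theorem [F] that quadratic monomial algebras are Koszul. The sequences of faces, with their excluded relative positions, mirror the normal form of Cartier and Foata [CF] for words in partially commuting letters.

We will prove the proposition by showing that a certain family of complexes of $R$-modules is closed under passing to syzygies. This requires some notation and two lemmas.

**(2.2)** Write $\mathcal A(Y,W)$ for the Dolbeault complex of global smooth $(0,\bullet)$-forms on $Y$ with values in $W$. Let $Y$ be a compact complex manifold, $W$ a line bundle on $Y$, $\zeta:Y\to E$ a holomorphic map, and $\Lambda\subset\mathbb Z^n$ a finite set, possibly empty. Put
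$$M=M(Y,W,\zeta,\Lambda)=\bigoplus_{\operatorname{supp}m\subset\Lambda}\mathcal A(Y,W\otimes\zeta^*\mathcal L_m),$$
graded by the degree of $m$. The rule
$$(f\phi)_m=\sum_{m'm''=m}\zeta^*(f_{m'})\,\phi_{m''}$$
makes $M$ a bounded complex of graded $R$-modules. If $Y$ is a point and $\Lambda=\emptyset$, then $M=\mathbb C$.

We define a second complex $F$ by $F_0=\mathcal A(Y,W)$ and
$$F_k=\Big(\prod_{\deg m=k}\mathcal A(Y\times E,\,W\boxtimes\mathcal L_m)\Big)^\Gamma\qquad(k\ge1).$$
Here $\Gamma$ acts by translations on the factor $E$. The ring $R$ acts by the same rule as before, with $f_{m'}$ pulled back from $E$ and the elements of $F_0$ pulled back from $Y$. Since $H^1(E,\mathcal L_m)=0$ for $m\ne1$, the Künneth formula shows that the natural map
$$\mathcal A(Y,W)\otimes_{\mathbb C}R\longrightarrow F\tag{2.2.1}$$
is a quasi-isomorphism. Restriction to the graph of $\zeta$ of the components with $\operatorname{supp}m\subset\Lambda$ gives an $R$-linear map of complexes $\rho:F\to M$.

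For $u\in\Gamma$ let $G_u\subset Y\times E$ be the graph of $\zeta+a(u)$. These smooth divisors are pairwise disjoint, because $a$ is injective. We identify a finite set $Z\subset\Gamma$ with the divisor $\sum_{u\in Z}G_u$. For a vertex $v$, a monomial $m\neq1$ and a face $\tau$, put
$$Z_v=\Gamma\cap(\Lambda-v),\qquad Z_m=\bigcap_{v\in\operatorname{supp}m}Z_v,\qquad Z^\tau=\bigcup_{v\in\tau}Z_v .$$
Finally let $N_0=0$ and
$$N_k=\Big(\prod_{\deg m=k}\mathcal A\big(Y\times E,\,(W\boxtimes\mathcal L_m)(-Z_m)\big)\Big)^\Gamma\qquad(k\ge1).$$
If $m''\ne1$ divides $m$, then $Z_m\subset Z_{m''}$. Hence $N$ is a subcomplex of $R$-submodules of $F$.

**Lemma 2.3.** *The map $\rho$ is surjective and kills $N$, and $N\to\ker\rho$ is a quasi-isomorphism.*

*Proof.* In degree $0$ the map $\rho$ is the identity. In positive degrees all three complexes split according to the orbits of monomials.

Fix $m\ne1$ and put $B=W\boxtimes\mathcal L_m$. The orbit of $m$ contributes $\mathcal A(Y\times E,B)$ to $F$. A translate $m+u$ is supported in $\Lambda$ exactly when $u\in Z_m$. By invariance, restricting $\phi_{m+u}$ to $G_0$ amounts to restricting $\phi_m$ to $G_u$. So on this orbit $\rho$ is the restriction map
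$$\mathcal A(Y\times E,B)\longrightarrow\mathcal A(Z_m,B|_{Z_m}).$$
It is surjective, both on sheaves and on global sections. At the level of sheaves its kernel is a fine resolution of $B(-Z_m)$. The Dolbeault complex of $B(-Z_m)$ is another fine resolution, and it maps to the first by a map that extends the identity. Taking global sections gives the claim. ∎

For a face $\tau$ we now define a new member of our family:
$$M_\tau=M\big(Y\times E,\ (W\boxtimes\mathcal L_\tau)(-Z^\tau),\ \mathrm{pr}_E,\ \operatorname{st}(\tau)\big).$$

**Lemma 2.4.** *There is a finite exact sequence of complexes of graded $R$-modules*
$$\cdots\to T^{(3)}\to T^{(2)}\to T^{(1)}\to N\to0,\qquad T^{(s)}\cong\bigoplus_{\tau\in\Sigma,\ |\tau|=s}M_\tau(-s).$$

*Proof.* We use a variant of the Taylor complex [T]. Fix $m\ne1$, with support $S$, and order $\mathbb Z^n$ lexicographically. The inclusions of ideal sheaves, with the simplicial signs, give a complex
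$$\cdots\to\bigoplus_{\tau\subset S,\ |\tau|=2}\mathcal O(-Z^\tau)\to\bigoplus_{v\in S}\mathcal O(-Z_v)\to\mathcal O(-Z_m)\to0\tag{2.4.1}$$
on $Y\times E$.

We claim that (2.4.1) is exact. Away from the finitely many graphs involved, it is the augmented chain complex $C$ of the simplex $S$ with coefficients in $\mathcal O$, which is exact. Near a point of $G_u$, with local equation $\xi$, it contains the exact subcomplex $\xi C$. Let $S'=\{v\in S: u\notin Z_v\}$. If $S'=\emptyset$, the quotient by $\xi C$ is zero. Otherwise it is the augmented chain complex of the simplex $S'$ with coefficients in $\mathcal O/\xi$, which is exact. This proves the claim.

Tensor (2.4.1) with $W\boxtimes\mathcal L_m$ and apply $\mathcal A(Y\times E,-)$. This preserves exactness, since a bounded exact complex of vector bundles splits smoothly. Next take the product over all $m$ of a given degree, and then take $\Gamma$-invariants. The signs are invariant under translation and $\Gamma$ acts freely on the monomials, so this too preserves exactness. We obtain an exact sequence ending in $N$. An element of $T^{(s)}$ is an invariant family
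$$\phi_{\tau,m}\in\mathcal A\big(Y\times E,\,(W\boxtimes\mathcal L_m)(-Z^\tau)\big),\qquad|\tau|=s,\quad x_\tau\mid m .$$
Set $\phi_{\tau,m}=0$ when $x_\tau\nmid m$, and let $R$ act by
$$(f\phi)_{\tau,m}=\sum_{m'm''=m}f_{m'}\,\phi_{\tau,m''}.$$
The boundary maps change only $\tau$ and this action changes only $m$, so the boundary maps are $R$-linear.

An invariant family is freely determined by its components with $\tau\in\Sigma$. Being a face is a condition on pairs of vertices. Therefore $x_\tau m'$ is admissible if and only if $m'$ is admissible and supported in $\operatorname{st}(\tau)$. So the components with a given $\tau\in\Sigma$ form exactly $M_\tau(-s)$. ∎

**(2.5)** *Proof of Proposition 2.1.* For a bounded complex $C$ of nonnegatively graded $R$-modules put
$$e_{j,k}(C)=\dim H^{j-k}\big(C\otimes^{\mathbf L}_R\mathbb C\big)_k .$$
This is zero for $k<0$, and $e_{j,k}(\mathbb C)=b_{k-j,k}(R)$. It is subadditive in distinguished triangles, and
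$$e_{j,k}\big(C(-s)[s]\big)=e_{j,k-s}(C).$$

Let $M$ be as in (2.2). The part of degree $0$ of $M\otimes^{\mathbf L}_R\mathbb C$ is $M_0=\mathcal A(Y,W)$, so
$$e_{j,0}(M)=h^j(Y,W).\tag{2.5.1}$$
By Lemmas 2.3 and 2.4, $M$ is a finite iterated extension, in the derived category, of $F$ and the complexes $T^{(s)}[s]$. By (2.2.1), $e_{j,k}(F)=0$ for $k\ge1$. Hence
$$e_{j,k}(M)\le\sum_{\tau\in\Sigma}e_{j,k-|\tau|}(M_\tau)\qquad(k\ge1).\tag{2.5.2}$$

Start with $Y$ a point and $\Lambda=\emptyset$, so that $M=\mathbb C$, and apply (2.5.2) repeatedly. After the faces $\tau_1,\dots,\tau_l$ have been chosen, we are at the complex
$$M\big(E^l,\ W(\tau_1,\dots,\tau_l),\ \mathrm{pr}_l,\ \operatorname{st}(\tau_l)\big),$$
and the second index is $k-\sum|\tau_p|$. We stop when this index is no longer positive. If it is negative the term vanishes, and if it is zero we use (2.5.1). Taking $j=k-i$ proves the proposition. ∎

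**(2.6)** We record the Chern class of $W(\tau_1,\dots,\tau_l)$. Normalize Hermitian forms so that a point of $E$ has class $|x|^2$. The divisor $\{z_{p+1}-z_p=a(u)\}$ is the pull-back of a point under a difference map. So the class is
$$\Phi(x)=d\sum_{p=1}^l s_p|x_p|^2-\sum_{p=1}^{l-1}D_p\,|x_{p+1}-x_p|^2,$$
where $s_p=|\tau_p|$ and $D_p=|Z(\tau_p,\tau_{p+1})|$. Put
$$\kappa=\kappa(\Gamma)=\max_{c\in\mathbb Z^n}|\mathcal D\cap(c+\Gamma)| .$$
Every star lies in a translate of $\mathcal D$, so
$$D_p\le\kappa\,s_{p+1}.\tag{2.6.1}$$

## 3. Simplices, theta functions and degenerations of abelian varieties

To apply Proposition 2.1 we must exhibit a face ring as a limit of rings $R(L)$. From now on $n=g-1$ and
$$\mathcal D=\{0,1\}^n\cup\{0,-1\}^n,\qquad|\mathcal D|=2^g-1 .$$
The faces are the chains $v_1<\dots<v_s$, for the coordinatewise order, with $v_s-v_1\in\{0,1\}^n$. They are the simplices of the Freudenthal triangulation of $\mathbb R^n$. The next lemma expresses the well-known fact that this triangulation is unimodular and Delaunay. We include the short proof.

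Let $Q$ be the integral symmetric matrix of the positive definite form
$$Q[v]=\sum_i v_i^2+\sum_{i<j}(v_i-v_j)^2 .$$
For $k\ge1$ and $u\in\mathbb Z^n$ put
$$\mu_k(u)=\min\Big\{\sum_{j=1}^kQ[v^{(j)}]\ :\ v^{(j)}\in\mathbb Z^n,\ \sum_{j=1}^kv^{(j)}=u\Big\}.$$
Translating all the $v^{(j)}$ by $\gamma\in\mathbb Z^n$ gives
$$\mu_k(u+k\gamma)=\mu_k(u)+2\,u^{T}Q\gamma+kQ[\gamma].\tag{3.1}$$

**Lemma 3.2.** *For each $k\ge1$ and $u\in\mathbb Z^n$ there is exactly one admissible monomial $m_k(u)=x_{v^{(1)}}\cdots x_{v^{(k)}}$ with $\sum v^{(j)}=u$. Up to order, this is the only decomposition of $u$ that attains $\mu_k(u)$. Consequently*
$$\mu_k(u')+\mu_{k'}(u'')\ge\mu_{k+k'}(u'+u''),$$
*with equality if and only if $m_k(u')\,m_{k'}(u'')=m_{k+k'}(u'+u'')$.*

*Proof.* Let $\mathbf 1=(1,\dots,1)$. The vectors $\lfloor(u+j\mathbf 1)/k\rfloor$, $0\le j<k$, have sum $u$ and define an admissible monomial. For uniqueness, list the vertices of an admissible monomial in increasing order. Each coordinate then gives a nondecreasing sequence of integers whose terms differ by at most $1$, and such a sequence is determined by its sum.

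Let $\ell$ run through the linear forms $v_i$ and $v_i-v_j$, so that $Q=\sum\ell^2$. An integer vector $v$ lies in $\mathcal D$ if and only if $|\ell(v)|\le1$ for all $\ell$. Integers with a given sum have the smallest sum of squares exactly when any two of them differ by at most $1$. So the admissible decomposition minimizes all the sums $\sum_j\ell(v^{(j)})^2$ at once, and every other decomposition fails to minimize one of them. ∎

The following count is needed only in Section 5.

**Lemma 3.3.** *For any two faces $\sigma$ and $\tau$ we have $|\operatorname{st}(\sigma)-\tau|\le g\,2^{g-1}$.*

*Proof.* Since $\mathcal D=-\mathcal D$, it is enough to bound $|\mathcal D+\tau|$. We may assume that $\tau$ is a maximal face $v_0<v_1<\dots<v_n=v_0+\mathbf 1$, whose steps are unit vectors. Then $\mathcal D+\tau$ is the union of the cubes $y+\{0,1\}^n$, where $y$ runs along the path
$$v_0-\mathbf 1,\ v_1-\mathbf 1,\ \dots,\ v_n-\mathbf 1=v_0,\ v_1,\ \dots,\ v_n .$$
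This path has $2n$ unit steps, and each step adds at most $2^{n-1}$ new points. The total is at most $2^n+2n\,2^{n-1}=g\,2^{g-1}$. ∎

**(3.4)** Fix a type $(d_1,\dots,d_g)$ and put $d=d_g$. We say that $\Gamma\subset\mathbb Z^n$ is *adapted* to the type if
$$\mathbb Z^n/\Gamma\cong\mathbb Z/d_1\oplus\dots\oplus\mathbb Z/d_{g-1}.$$
For the type $(1,\dots,1,d)$ this means $\Gamma=\mathbb Z^n$, and then $\kappa=2^g-1$.

Write $\mathbf e(x)=\exp(2\pi i x)$. Choose $\omega$ with $\operatorname{Im}\omega>0$ and let $E=\mathbb C/(\mathbb Z+d\omega\mathbb Z)$. Let $\mathcal L$ be the line bundle of degree $d$ whose sections satisfy
$$f(z+1)=f(z),\qquad f(z+d\omega)=\mathbf e(-d^2\omega/2-dz)\,f(z).$$
Choose $b\in\mathbb C^n$ so that $1,\omega,b_1,\dots,b_n$ are linearly independent over $\mathbb Q$, and let $a(v)$ be the class of $b\cdot v$ in $E$. Then $a$ is injective. Let $R$ be the face ring of these data.

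By Lemma 3.2 we may index the admissible monomials of degree $k$ by $u\in\mathbb Z^n$. Then $R_k$ is the space of families $(\phi_u)_{u\in\mathbb Z^n}$ of entire functions such that
$$\phi_u(z+1)=\phi_u(z),\qquad\phi_u(z+d\omega)=\mathbf e\big(-kd^2\omega/2-d(kz+b\cdot u)\big)\,\phi_u(z),\tag{3.4.1}$$
$$\phi_{u+k\gamma}(z)=\phi_u(z+b\cdot\gamma)\qquad(\gamma\in\Gamma).\tag{3.4.2}$$
In particular,
$$\dim R_k=[\mathbb Z^n:k\Gamma]\cdot kd=k^g\,d_1\cdots d_g .$$

**Proposition 3.5.** *Let $\Gamma$ be adapted to $(d_1,\dots,d_g)$. If $b_{i,k}(R)=0$, then $b_{i,k}(R(L))=0$ for some polarized abelian variety $(X,L)$ of this type.*

*Proof.* For $\operatorname{Im}t\gg0$ the symmetric matrix
$$\Omega=\begin{pmatrix}2tQ&b\\ b^{T}&\omega\end{pmatrix}$$
has positive definite imaginary part. Let $\Pi=\Gamma\oplus d\mathbb Z\subset\mathbb Z^g$ and $X_t=\mathbb C^g/(\mathbb Z^g+\Omega\Pi)$. Let $L_t$ be the pull-back of the principal theta bundle of $\mathbb C^g/(\mathbb Z^g+\Omega\mathbb Z^g)$. Its type is given by the elementary divisors of $\Pi\subset\mathbb Z^g$, which are $d_1,\dots,d_g$.

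The sections of $L_t^{\otimes k}$ are the $\mathbb Z^g$-periodic entire functions $f$ such that
$$f(x+\Omega y)=\mathbf e\big(-k\,y^T\Omega y/2-k\,y\cdot x\big)f(x)\qquad(y\in\Pi).$$
Write $x=(w,z)\in\mathbb C^n\times\mathbb C$ and $q=\mathbf e(t)$, and expand
$$f(w,z)=\sum_{u\in\mathbb Z^n}f_u(z)\,\mathbf e(u\cdot w).$$
Periodicity and the equation for $y=(0,d)$ say that each $f_u$ satisfies (3.4.1). The equation for $y=(\gamma,0)$ says that
$$f_{u+k\gamma}(z)=q^{\,2u^TQ\gamma+kQ[\gamma]}\,f_u(z+b\cdot\gamma).$$
By (3.1), the functions $\phi_u=q^{-\mu_k(u)}f_u$ therefore satisfy (3.4.2). This defines an injective linear map $H^0(L_t^{\otimes k})\to R_k$. It is an isomorphism, because the dimensions agree.

Under these isomorphisms the multiplication of $R(L_t)$ becomes the following product on the fixed graded vector space $R$. For $\phi\in R_k$ and $\phi'\in R_{k'}$,
$$(\phi*_q\phi')_u=\sum_{u'+u''=u}q^{\,\mu_k(u')+\mu_{k'}(u'')-\mu_{k+k'}(u)}\ \phi_{u'}\,\phi'_{u''}.$$
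For one fixed small $q\ne0$ this series converges absolutely at every $z$, since the Fourier series of $f$ and $f'$ do. By Lemma 3.2 the exponents are nonnegative integers, and the terms with exponent zero add up to the product $(\phi\phi')_u$ of the face ring. By dominated convergence, $\phi*_q\phi'\to\phi\phi'$ pointwise as $q\to0$, and hence in the finite-dimensional space $R_{k+k'}$. The proposition now follows from Observation 1.2. ∎

## 4. Normal presentation on general abelian varieties

We keep the notation of Section 3. We begin with the criterion for an arbitrary type.

**Theorem 4.1.** *Let $\Gamma$ be adapted to the type $(d_1,\dots,d_g)$. If $d_g>3\kappa(\Gamma)$, then a general polarized abelian variety of this type is normally presented.*

*Proof.* By Lemma 1.3 and Proposition 3.5 it suffices to show that $b_{i,k}(R)=0$ for $i\in\{1,2\}$ and $k>i$. By Proposition 2.1 it suffices in turn to show that
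$$H^{k-i}\big(E^l,W(\tau_1,\dots,\tau_l)\big)=0\qquad\text{whenever }s_1+\dots+s_l=k .$$
By Theorem 1.4 this holds if the form $\Phi$ of (2.6) is positive definite on a subspace of dimension at least $i+1-(k-l)$.

The form $\Phi$ is always positive on the line $x_1=\dots=x_l$. This settles every case with $k-l\ge i$. There remain the following three:

(4.1.1) $i=1$ and $l=k\ge2$, where we need a subspace of dimension $2$;

(4.1.2) $i=2$ and $l=k-1\ge2$, where we need a subspace of dimension $2$;

(4.1.3) $i=2$ and $l=k\ge3$, where we need a subspace of dimension $3$.

In the first two cases we restrict $\Phi$ to the plane $x_2=\dots=x_l$. There it equals
$$d\,s_1|x_1|^2+d\,(k-s_1)|x_2|^2-D_1|x_1-x_2|^2 .$$
By the Cauchy–Schwarz inequality this is positive definite as soon as
$$D_1\Big(\frac1{s_1}+\frac1{k-s_1}\Big)<d .\tag{4.1.4}$$

In case (4.1.1) all $s_p$ equal $1$. By (2.6.1) we have $D_1\le\kappa$, so the left side of (4.1.4) is at most $2\kappa<d$.

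In case (4.1.2) all $s_p$ are at most $2$, so $D_1\le2\kappa$. Since $k\ge3$, the bracket in (4.1.4) is at most $3/2$. So the left side is at most $3\kappa<d$.

In case (4.1.3) all $s_p$ equal $1$ and all $D_p$ are at most $\kappa$. On the three-dimensional space $x_3=\dots=x_l$ we get
$$\Phi(x)\ \ge\ d\big(|x_1|^2+|x_2|^2+|x_3|^2\big)-\kappa\big(|x_1-x_2|^2+|x_2-x_3|^2\big).$$
The form $|x_1-x_2|^2+|x_2-x_3|^2$ has eigenvalues $0$, $1$ and $3$. Since $d>3\kappa$, the right side is positive definite. ∎

We can now prove the main theorem.

**Theorem 4.2.** *Let $g\ge2$.*

(a) *A general polarized abelian variety of dimension $g$ and type $(1,\dots,1,d)$ is normally presented if $d\ge3\cdot2^g-2$.*

(b) *If an ample line bundle $L$ on an abelian variety of dimension $g$ is normally presented, then $h^0(L)>3\cdot2^g-2\,(3/2)^g$.*

*Proof.* Part (a) is Theorem 4.1 with $\Gamma=\mathbb Z^n$ and $\kappa=2^g-1$.

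Part (b) is a dimension count. Let $\chi=h^0(L)$, so that $h^0(L^{\otimes k})=k^g\chi$, and let $I$ be the ideal of $X$. Normal generation gives $\binom{\chi+1}2\ge2^g\chi$, that is, $\chi\ge2^{g+1}-1$. The surjectivity of $H^0(L)\otimes I_2\to I_3$ gives
$$\chi\left(\binom{\chi+1}2-2^g\chi\right)\ge\binom{\chi+2}3-3^g\chi ,$$
which simplifies to
$$\chi\,(3\cdot2^g-\chi)\le3^{g+1}-1 .\tag{4.2.1}$$
Hence
$$3\cdot2^g-\chi\le\frac{3^{g+1}-1}{2^{g+1}-1}<2\,(3/2)^g .\qquad∎$$

The same asymptotic threshold holds for other types.

**Corollary 4.3.** *Fix positive integers $e_1\mid e_2\mid\dots\mid e_s$ and $\varepsilon>0$. For all sufficiently large $g$, a general $(X,L)$ of dimension $g$ and type $(1,\dots,1,e_1,\dots,e_s,d)$ is normally presented if $h^0(L)\ge(3+\varepsilon)2^g$. It is not normally presented if $h^0(L)\le(3-\varepsilon)2^g$.*

*Proof.* The second assertion follows from Theorem 4.2(b).

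For the first, divide the $n$ coordinates into $s$ blocks of sizes $n_j\ge\lfloor n/s\rfloor$. Map the $j$-th block onto $\mathbb Z/e_j$ by $v\mapsto\sum_i2^{i-1}v_i$, and let $\Gamma$ be the kernel of the resulting map $\mathbb Z^n\to\bigoplus\mathbb Z/e_j$. This $\Gamma$ is adapted to the type. On $\{0,1\}^{n_j}$ the sum $\sum_i2^{i-1}v_i$ takes $2^{n_j}$ consecutive values, each once. Therefore
$$\kappa(\Gamma)\le2\prod_{j=1}^s\Big\lceil\frac{2^{n_j}}{e_j}\Big\rceil=(1+o(1))\,\frac{2^g}{e_1\cdots e_s}.$$
Since $h^0(L)=e_1\cdots e_s\,d$, Theorem 4.1 applies for large $g$. ∎

**(4.4)** The following table compares the bounds for normal presentation in type $(1,\dots,1,d)$. The first row is the least $d\ge2^{g+1}-1$ allowed by (4.2.1).

| $g$ | 2 | 3 | 4 | 5 |
|---|---|---|---|---|
| necessary | 10 | 20 | 43 | 88 |
| sufficient, by Theorem 4.2 | 10 | 22 | 46 | 94 |
| sufficient, by [I2] | 13 | 40 | 121 | 364 |

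For $g=2$ our bound is exact and agrees with [GrP]. For $g\ge3$ there remain fewer than $2(3/2)^g$ values of $d$ that we do not decide. Case (4.1.1) uses only $d>2\kappa$, which in type $(1,\dots,1,d)$ is exactly Ito's sharp bound $d\ge2^{g+1}-1$ for normal generation.

## 5. Koszul algebras

For normal presentation it was enough that $\Phi$ have two or three positive eigenvalues. If $\Phi$ is always positive definite, Proposition 2.1 kills every nonlinear Tor group. This gives the following result.

**Theorem 5.1.** *Let $\Gamma$ be adapted to the type $(d_1,\dots,d_g)$. Put $\kappa=\kappa(\Gamma)$ and $\nu=g\cdot\min(\kappa,2^{g-1})$. If $d_g\ge\nu+3\kappa$, then $R(L)$ is Koszul for a very general $(X,L)$ of this type.*

*Proof.* By Lemma 1.3, Propositions 2.1 and 3.5, and Theorem 1.4, it suffices to show that $\Phi$ is positive definite for every sequence of faces $\tau_1,\dots,\tau_l$.

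A face has at most $g$ vertices. So (2.6.1) and Lemma 3.3 give
$$D_p\le\overline D_p:=\min(\kappa\,s_{p+1},\nu).$$
We will use the identity
$$|x-y|^2=\Big(1+\frac1s\Big)|x|^2+(1+s)|y|^2-\frac1s\,|x+sy|^2 .$$
Replace $D_p$ by $\overline D_p$ in $\Phi$, and apply the identity to $(x_p,x_{p+1})$ with $s=s_{p+1}$. We get
$$\Phi(x)\ \ge\ \sum_{p=1}^l(d\,s_p-\alpha_p-\beta_p)\,|x_p|^2+\sum_{p=1}^{l-1}\frac{\overline D_p}{s_{p+1}}\,\big|x_p+s_{p+1}x_{p+1}\big|^2 .\tag{5.1.1}$$
Here $\alpha_l=\beta_1=0$, and otherwise
$$\alpha_p=\Big(1+\frac1{s_{p+1}}\Big)\overline D_p\le\nu+\kappa,$$
$$\beta_p=(1+s_p)\,\overline D_{p-1}=(s_p-1)\overline D_{p-1}+2\overline D_{p-1}\le(s_p-1)\nu+2\kappa s_p .$$
It follows that
$$\alpha_p+\beta_p\le s_p\nu+(2s_p+1)\kappa\le s_p(\nu+3\kappa)\le d\,s_p .$$
So every coefficient in (5.1.1) is nonnegative. The coefficient of $|x_1|^2$ is positive, because $\beta_1=0$. If the right side of (5.1.1) vanishes, then $x_1=0$, and the second sum forces $x_2=\dots=x_l=0$ in turn. Thus $\Phi$ is positive definite. ∎

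Taking $\Gamma=\mathbb Z^n$, we obtain:

**Corollary 5.2.** *If $d\ge(g+6)2^{g-1}-3$, then a very general polarized abelian variety of dimension $g$ and type $(1,\dots,1,d)$ has Koszul coordinate ring.*

In the other direction, the usual test on the Hilbert series shows that the constant $3$ of Theorem 4.2 is too small for the Koszul property.

**Proposition 5.3.** *Let $\varepsilon>0$. For all sufficiently large $g$, if $L$ is an ample line bundle on an abelian variety of dimension $g$ and $R(L)$ is Koszul, then $h^0(L)>(4-\varepsilon)2^g$.*

*Proof.* Let $H(t)=1+h^0(L)\sum_{k\ge1}k^gt^k$ be the Hilbert series of $R(L)$, and write $h^0(L)=\lambda\,2^g$. Put
$$G(x)=H(-x/2^g)=1-\lambda x+\lambda x^2+\lambda\sum_{k\ge3}\Big(\frac{k}{2^{k-1}}\Big)^g(-x)^k .$$
If $R(L)$ is Koszul, then $1/G$ has nonnegative Taylor coefficients ([PP], Chapter 2, §2). Also $\lambda\ge2-2^{-g}$, by normal generation.

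Suppose that the proposition fails. Then there is a sequence of Koszul examples with $g\to\infty$ and $\lambda\to\lambda_0\in[2,4)$. Along it, $G$ converges uniformly on the closed unit disc to $1-\lambda_0x+\lambda_0x^2$. This polynomial is positive on the real line, and its zeros have modulus $\lambda_0^{-1/2}<1$. By Hurwitz's theorem, for large $g$ the function $G$ has a zero in the open unit disc, while it has none on $[0,1]$.

So the Taylor series of $1/G$ has radius of convergence $r<1$ and is not singular at $x=r$. This contradicts Pringsheim's theorem on series with nonnegative coefficients. ∎

Combining this with Theorem 4.2, we find that the two properties differ for general abelian varieties over a long range of degrees.

**Corollary 5.4.** *Let $\varepsilon>0$ and let $g$ be sufficiently large. If $3\cdot2^g-2\le d\le(4-\varepsilon)2^g$, then a general polarized abelian variety of type $(1,\dots,1,d)$ is normally presented, but its coordinate ring is not Koszul.*

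**(5.5)** When all the faces are single vertices, $\Phi$ is positive definite as soon as $d\ge4(2^g-1)$. This agrees asymptotically with Proposition 5.3. The extra factor of order $g$ in Corollary 5.2 comes from sequences in which a vertex is followed by a large face. We do not know whether it can be removed.
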